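\documentclass[11pt,fleqn]{article}
\usepackage{fullpage}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[boxed]{algorithm}
\usepackage[noend]{algorithmic}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\spr}{spr}
\DeclareMathOperator{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\providecommand{\eqdef}{:=}

\title{Metric Cores of Minor-Free Graphs\\ and an $O(\sqrt{\ln r})$-Approximation for Sparsest Cut}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Randomized low-diameter decompositions allow one to replace the number of vertices $n$ by the size $r$ of an excluded clique minor in many approximation guarantees. For Sparsest Cut they give the ratio $O(\ln r)$, the analogue of the Leighton--Rao theorem. They can give no more, because the $O(\ln r)$ decomposition bound is tight.

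We show that this loss is always caused by a small set of vertices. For every probability measure on an edge-weighted $K_r$-minor-free graph and every $\Delta>0$, either two sets of constant measure are at distance more than $\Delta$, or most of the measure lies within distance $5\Delta$ of $O(r^2\ln^3 r)$ vertices. The exponent $2$ is optimal.

As a result, the Arora--Rao--Vazirani theorem holds with $r$ in place of $n$. Sparsest Cut with uniform or product demands, its vertex version, and treewidth can all be approximated within $O(\sqrt{\ln r})$ in time polynomial in the input size, uniformly in $r$. They can also be approximated within an absolute constant, independent of $r$, in time $2^{O(r^2\ln^3 r)}$ times a polynomial.
\end{abstract}

\section{Introduction}\label{sec:intro}

Many algorithms for cut problems solve a relaxation whose variables are edge lengths, and then partition the resulting metric into clusters of small diameter. The approximation ratio of such an algorithm is governed by the following parameter.

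Let $G=(V,E,w)$ be a graph with positive edge lengths, and let $d_G$ be its shortest-path metric. For a vertex or a set of vertices $X$, write $B_G(X,\varrho)\eqdef\{v\in V: d_G(v,X)\le\varrho\}$. For a partition $\Pi$ of $V$, write $\Pi(x)$ for the cluster that contains $x$.

\begin{definition}\label{def:beta}
The graph $G$ is {\em $\beta$-decomposable} if for every $\Delta>0$ there is a random partition $\Pi$ of $V$ with the following two properties.
\begin{enumerate}
\renewcommand{\theenumi}{(\alph{enumi})}
\renewcommand{\labelenumi}{\theenumi}
\item Every cluster has $d_G$-diameter at most $\beta\Delta$.
\item Every $x\in V$ satisfies $\Pr[B_G(x,\Delta)\subseteq\Pi(x)]\ge 0.99$.
\end{enumerate}
\end{definition}

General $n$-vertex graphs have $\beta=O(\ln n)$, and this is tight \cite{Bar96}. A long line of work has sought to replace $n$ here by a structural parameter. For $K_r$-minor-free graphs, polynomial bounds in $r$ were obtained in \cite{KPR93,FT03,AGGNT19}. Kamma and Krauthgamer \cite{KK17} proved the bound $O(\ln(p\ln n))$ for graphs with separators made of $p$ shortest paths \cite{AG06}, as evidence for the conjecture that treewidth $t$ implies $\beta=O(\ln t)$. That conjecture was proved in \cite{FFIKLMZ24}. Finally, Conroy and Filtser \cite{CF25} obtained the optimal bound $\beta=O(\ln r)$ for all $K_r$-minor-free graphs.

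This settles what decompositions achieve, but not the cut problems that motivated them. In general graphs the ratio $O(\ln n)$ for Sparsest Cut \cite{LR99} was improved to $O(\sqrt{\ln n})$ by Arora, Rao and Vazirani \cite{ARV09}. In this paper we obtain the same improvement in terms of $r$.

\paragraph{Sparse Cuts and Separations.}
Both problems below are given a connected graph and a probability measure $\mu$ on $V$ that is not concentrated on one vertex. Taking $\mu$ uniform gives the uniform versions, and taking $\mu$ proportional to the weighted degrees gives conductance up to a factor $2$ and scaling. A ratio whose denominator is zero is regarded as infinite.

\begin{definition}\label{def:problems}
In {\em Sparsest Cut} the edges have positive capacities $c$, and the goal is to find $L\subset V$ of minimum sparsity
\[
\frac{c(E(L,V\setminus L))}{\mu(L)\,\mu(V\setminus L)} .
\]
A {\em separation} is a pair $(L,R)$ with $L\cup R=V$ and no edge between $L\setminus R$ and $R\setminus L$. In {\em Sparsest Separation} the vertices have positive capacities $c$, and the goal is to find a separation of minimum sparsity $c(L\cap R)/(\mu(L)\mu(R))$.
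\end{definition}

\subsection{Main Results}

Our main structural result is the following dichotomy. Throughout, we assume $4\le r\le n+1$. Numbers in the input are rational, and ``polynomial'' means polynomial in the input length with an absolute exponent.

\begin{theorem}\label{th:core}
Given a connected $K_r$-minor-free graph $G=(V,E,w)$, a probability measure $\mu$ on $V$ and $\Delta>0$, one can find in expected polynomial time one of the following.
\begin{enumerate}
\renewcommand{\theenumi}{(\alph{enumi})}
\renewcommand{\labelenumi}{\theenumi}
\item A {\em split}: sets $X,Y\subseteq V$ with $\mu(X),\mu(Y)\ge 1/20$ and $d_G(X,Y)>\Delta$.
\item A {\em core}: a set $S\subseteq V$ with $|S|=O(r^2\ln^3 r)$ and $\mu(B_G(S,5\Delta))\ge 19/20$.
\end{enumerate}
\end{theorem}

A decomposition yields either a split or one heavy ball of radius $O(\Delta\ln r)$. The point of Theorem~\ref{th:core} is that its radius does not depend on $r$. The size of the core is optimal up to the logarithmic factor. Indeed, a cubic expander on $\Theta(r^2)$ vertices has too few edges to contain a $K_r$ minor. With unit lengths, the uniform measure and a suitable constant $\Delta$, it has no split, and each of its cores has $\Omega(r^2)$ vertices.

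Theorem~\ref{th:core} lets us apply tools for general metrics to the core, where their loss depends only on $r$.

\begin{theorem}\label{th:sqrt}
Sparsest Cut and Sparsest Separation in $K_r$-minor-free graphs admit a randomized polynomial-time $O(\sqrt{\ln r})$-approximation. Moreover, the Goemans--Linial semidefinite relaxation of Sparsest Cut has integrality gap $O(\sqrt{\ln r})$ on these instances.
\end{theorem}

To our knowledge, the best previous ratio for both problems was $O(\min\{\ln r,\sqrt{\ln n}\})$, which follows from \cite{CF25,Rab08,ARV09,FHL08}. Since every graph excludes $K_{n+1}$, Theorem~\ref{th:sqrt} subsumes both bounds. It also gives $O(\sqrt{\ln g})$ for graphs of genus $g\ge2$. A recent preprint \cite{Ope26a} exhibits uniform instances with integrality gap $\Omega(\sqrt{\ln n}/(\ln\ln n)^3)$, so our bound on the gap is tight up to a factor $(\ln\ln r)^3$.

The core is also small enough to search exhaustively, which removes $r$ from the ratio altogether.

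\begin{theorem}\label{th:fpt}
There is an absolute constant $C$ such that Sparsest Cut and Sparsest Separation in $K_r$-minor-free graphs can be approximated within factor $C$ in expected time $2^{O(r^2\ln^3 r)}$ times a polynomial.
\end{theorem}

The ratios obtained from decompositions grow with $r$ even when $r$ is regarded as fixed. By the hardness result of \cite{Ope26b}, the running time in Theorem~\ref{th:fpt} cannot be polynomial in $r$ unless $\mathrm{NP}\subseteq\mathrm{BPP}$.

\begin{corollary}\label{cor:tw}
For a $K_r$-minor-free graph of treewidth $t\ge1$, one can compute a tree decomposition of width $O(t\sqrt{\ln r})$ in randomized polynomial time. One can compute a tree decomposition of width $O(t)$, with an absolute implied constant, in expected time $2^{O(r^2\ln^3 r)}$ times a polynomial.
\end{corollary}

Feige, Hajiaghayi and Lee \cite{FHL08} obtained width $O(t\sqrt{\ln t})$ in general graphs, and their method gives $O(t\ln r)$ when combined with \cite{CF25}. One can always take $r\le t+2$, so the first part of Corollary~\ref{cor:tw} subsumes both bounds.

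Our results concern product demands, as in Definition~\ref{def:problems}. We make no claim about arbitrary demands.

\subsection{Techniques}

\paragraph{Decomposing Subgraphs.}
As in \cite{AGGNT19,KK17}, we measure distances in carefully chosen subgraphs. Suppose we delete a set $U$ whose $\Delta$-neighborhood has small measure, and decompose $G\setminus U$. Most $\Delta$-balls are unaffected by the deletion. So unless we find a split of $G$ itself, one cluster holds most of the measure, and we can join that measure to a root by short paths that avoid $U$. The use of a decomposition to find either a split or a heavy cluster is due to \cite{KPR93,Rab08}.

\paragraph{Deleting Congested Vertices.}
We repeat this step, each time deleting the vertices whose $\Delta$-balls are heavily used by the earlier path systems. Short paths cannot load many distant balls, so the deleted set is covered by few balls. If its neighborhood ever has large measure, their centers give a core or a split. Otherwise we obtain many path systems that rarely cross, and sampling from them produces a $K_r$ minor. The decomposition parameter thus affects only the \emph{number} of centers, and not the radius.

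Growing a clique minor one tree at a time goes back to \cite{AST90,PRS94}, and extracting a minor from a flow with few crossings goes back to Biswal, Lee and Rao \cite{BLR10}. Recent work on the Alon--Seymour--Thomas conjecture \cite{Lin26,CLS26} also avoids the logarithmic loss of decompositions. It concerns the worst-case size of a separator, whereas we compare with the optimum of the given instance.

\paragraph{From Cores to Cuts.}
For Theorem~\ref{th:sqrt} we apply the theorem of \cite{ARV09} to the core. For Theorem~\ref{th:fpt} we update the lengths by multiplicative weights, following Garg and K\"onemann \cite{GK07}, until the optimal separation nearly respects the Voronoi partition of one of the cores. We then guess the side of each center and finish with a minimum cut, in the manner of Andersen and Lang \cite{AL08}.

\subsection{Preliminaries}

\paragraph{Nets and Spread.}
A {\em $\varrho$-net} of $U\subseteq V$ is a maximal subset of $U$ whose points are at pairwise $d_G$-distance more than $\varrho$. Every point of $U$ is then within distance $\varrho$ of the net. The {\em spread} of $f:V\to\R$ is
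\[
\spr_\mu(f)\eqdef\E_{x,y\sim\mu}|f(x)-f(y)| ,
\]
where $x$ and $y$ are independent. Unless another metric is named, ``$1$-Lipschitz'' refers to $d_G$. A semimetric $d$ has {\em negative type} if $\sqrt d$ is Euclidean.

\paragraph{Known Results.}
We use three published theorems. The first is the padded decomposition of \cite{CF25}, with the radius of the padded ball set to a $\Theta(1/\ln r)$ fraction of the diameter. For a disconnected graph it is applied to each component.

\begin{theorem}[\cite{CF25}]\label{th:CF}
There is an absolute constant $c_1>0$ such that every $K_r$-minor-free graph is $(c_1\ln r)$-decomposable, and the partition can be sampled in expected polynomial time.
\end{theorem}

\begin{theorem}[\cite{Kos84,Tho84}]\label{th:KT}
There is an absolute constant $c_2>0$ such that every graph of average degree at least $c_2r\sqrt{\ln r}$ has a $K_r$ minor.
\end{theorem}

\begin{theorem}[\cite{ARV09}; see \cite{FHL08} for this weighted form]\label{th:ARV}
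Let $k\ge2$. Given a semimetric $d$ of negative type on at most $k$ points and a probability measure $\nu$ on them, one can find in randomized polynomial time a real function $g$ that is $1$-Lipschitz with respect to $d$ and satisfies $\spr_\nu(g)\ge\E_{x,y\sim\nu}d(x,y)/\alpha$, where $1\le\alpha=O(\sqrt{\ln k})$.
\end{theorem}

\section{Finding a Split or a Core}\label{sec:core}

In this section we prove Theorem~\ref{th:core}. Set
\[
h\eqdef\lceil c_1\ln r\rceil+1,\qquad
m\eqdef\big\lceil 4c_2r\sqrt{\ln r}\,\big\rceil+1,\qquad
\tau\eqdef\frac1{8hm},\qquad
k\eqdef 8h^2m^2 .
\]
Note that $k=O(r^2\ln^3 r)$. Call a path {\em short} if its length is at most $(h-1)\Delta$. A short path contains at most $h$ vertices at pairwise $d_G$-distance more than $\Delta$. By taking a $\Delta$-net, we see that its vertices are covered by at most $h$ balls of radius $\Delta$ whose centers lie on the path.

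The procedure is given as Algorithm~\ref{alg:core}. It works in rounds. Round $i$ either returns an answer or constructs a set $A_i$, a root $z_i$, a path $P_i(x)$ from $z_i$ to each $x\in A_i$, and the resulting {\em load} $\lambda_i(v)$ on the ball around each vertex $v$.

\begin{algorithm}[ht]
\begin{algorithmic}[1]
\REQUIRE A connected $K_r$-minor-free graph $G$, a probability measure $\mu$, and $\Delta>0$.
\ENSURE A split or a core.
\FOR{$i=1$ to $m$}
\STATE let $U_i\leftarrow\{v\in V:\sum_{j<i}\lambda_j(v)\ge\tau\}$, and let $G_i\leftarrow G\setminus U_i$.
\IF{$\mu(B_G(U_i,\Delta))\ge 1/20$}\label{l:test}
\STATE let $S$ be a $3\Delta$-net of $U_i$.\label{l:net}
\STATE \textbf{if} $\mu(B_G(S,5\Delta))\ge 19/20$ \textbf{then return} the core $S$.
\STATE \textbf{return} the split $\big(B_G(S,4\Delta),\,V\setminus B_G(S,5\Delta)\big)$.\label{l:split1}
\ENDIF
\STATE sample partitions $\Pi$ of $G_i$ by Theorem~\ref{th:CF} until the set $I\eqdef\{x\in V(G_i):B_G(x,\Delta)\subseteq\Pi(x)\}$ has $\mu(I)\ge 9/10$.\label{l:sample}
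\IF{every cluster $K\in\Pi$ has $\mu(K\cap I)<3/4$}
\STATE \textbf{return} a split whose two sides are unions of the sets $K\cap I$.\label{l:split2}
\ENDIF
\STATE let $A_i\leftarrow K\cap I$ for the cluster $K$ with $\mu(K\cap I)\ge 3/4$, and pick $z_i\in A_i$.
\STATE for each $x\in A_i$, let $P_i(x)$ be a shortest path in $G_i$ from $z_i$ to $x$.
\STATE for each $v\in V$, let $\lambda_i(v)\leftarrow\mu\{x\in A_i:P_i(x)\cap B_G(v,\Delta)\ne\emptyset\}$.
\ENDFOR
\end{algorithmic}
\caption{Split-Or-Core$(G,\mu,\Delta)$}
\label{alg:core}
\end{algorithm}

The graph $G_i$ is $K_r$-minor-free, so Theorem~\ref{th:CF} applies to it. Its clusters have $d_{G_i}$-diameter at most $(h-1)\Delta$. Hence every path $P_i(x)$ is short and avoids $U_i$.

We first check that line~\ref{l:sample} is efficient. If $x\notin B_G(U_i,\Delta)$, then no path of length at most $\Delta$ from $x$ meets $U_i$. Thus $B_G(x,\Delta)=B_{G_i}(x,\Delta)$, and $\Pr[x\notin I]\le0.01$. By Markov's inequality, with probability at least $4/5$ the vertices outside $B_G(U_i,\Delta)\cup I$ have measure at most $1/20$. The test in line~\ref{l:test} failed, so in that event $\mu(I)\ge9/10$. The expected number of samples is therefore at most $5/4$.

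Next we check that the returned splits are valid. In line~\ref{l:split1}, the first set contains $B_G(U_i,\Delta)$, the second has measure more than $1/20$, and their distance exceeds $\Delta$. In line~\ref{l:split2}, the sets $K\cap I$ of distinct clusters are at distance more than $\Delta$ by the definition of $I$. Add these sets to $X$ in decreasing order of measure until $\mu(X)\ge1/20$. Either $X$ is a single one of these sets or $\mu(X)<1/10$, so in both cases $\mu(X)<3/4$. Then $Y\eqdef I\setminus X$ has measure more than $3/20$, and $(X,Y)$ is a split.

To bound the size of a returned core, consider the net $S$ of line~\ref{l:net}. Suppose a short path meets $B_G(s,\Delta)$ for several $s\in S$, and choose one meeting point for each. These points are at pairwise distance more than $3\Delta-2\Delta=\Delta$, so there are at most $h$ of them. It follows that $\sum_{s\in S}\lambda_j(s)\le h$ for every $j<i$. Since $S\subseteq U_i$,
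\[
\tau|S|\le\sum_{j<i}\sum_{s\in S}\lambda_j(s)\le mh ,
\]
and hence $|S|\le mh/\tau=k$.

It remains to show that the algorithm always returns an answer.

\begin{lemma}\label{l:minor}
If Algorithm~\ref{alg:core} completes all $m$ rounds without returning, then $G$ has a $K_r$ minor.
\end{lemma}

\begin{proof}
Fix such an execution. For each unordered pair $\{i,j\}$ of distinct elements of $[m]$, sample a vertex $x_{ij}=x_{ji}$ from $\mu$, independently for different pairs. Call the pair {\em alive} if $x_{ij}\in A_i\cap A_j$. This has probability at least $1/2$, because $\mu(A_i),\mu(A_j)\ge3/4$. An alive pair has two paths,
\[
Q_{i,j}\eqdef P_i(x_{ij})\qquad\text{and}\qquad Q_{j,i}\eqdef P_j(x_{ij}),
\]
which start at $z_i$ and $z_j$ respectively and both end at $x_{ij}$. A {\em conflict} consists of two paths $Q_{i',j'}$ and $Q_{i,j}$ that share a vertex, where $i'<i$ and $\{i',j'\}\ne\{i,j\}$.

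Fix an ordered pair $(i,j)$, and condition on a value of $x_{ij}$ for which $\{i,j\}$ is alive. Cover $Q_{i,j}$ by balls $B_G(v,\Delta)$, $v\in N$, where $|N|\le h$ and $N$ lies on the path. The path avoids $U_i$, so $\sum_{i'<i}\lambda_{i'}(v)<\tau$ for every $v\in N$. If $\{i',j'\}\ne\{i,j\}$, then $x_{i'j'}$ is independent of $x_{ij}$. Hence the probability that $Q_{i',j'}$ exists and meets $B_G(v,\Delta)$ is at most $\lambda_{i'}(v)$. There are fewer than $m$ choices of $j'$ for each $i'$, so the expected number of conflicts in which $Q_{i,j}$ is the path with the larger first index is at most
\[
\sum_{v\in N}\sum_{i'<i}m\,\lambda_{i'}(v)\le hm\tau=\frac18 .
\]
Summing over $(i,j)$, the expected number of conflicts is at most $m(m-1)/8$. The expected number of alive pairs is at least $m(m-1)/4$. Fix an outcome in which the number of alive pairs exceeds the number of conflicts by at least $m(m-1)/8$, and for each conflict discard one of the two pairs involved.

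The remaining pairs form a graph on $[m]$ of average degree at least $(m-1)/4\ge c_2r\sqrt{\ln r}$. By Theorem~\ref{th:KT}, this graph has a $K_r$ minor. Repeatedly deleting vertices of degree at most one preserves this minor, because $r\ge4$. We obtain a graph $H$ of minimum degree at least $2$ that has a $K_r$ minor and satisfies the following property.
\begin{quote}
$(*)$ If $ij$ and $i'j'$ are distinct edges of $H$ and $i\ne i'$, then $Q_{i,j}$ and $Q_{i',j'}$ are disjoint.
\end{quote}

We now show that $H$ is a minor of $G$. Consider an edge $ij$ of $H$ with $j<i$. The vertex $i$ has another neighbor $j'$ in $H$, and $z_i$ lies on $Q_{i,j'}$, so $(*)$ gives $z_i\notin Q_{j,i}$. On the other hand, the last vertex $x_{ij}$ of $Q_{i,j}$ lies on $Q_{j,i}$. Let $Q'_{i,j}$ be the longest initial segment of $Q_{i,j}$ that is disjoint from $Q_{j,i}$. It contains $z_i$, and its last vertex is adjacent to a vertex of $Q_{j,i}$. For $i\in V(H)$ define
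\[
D_i\eqdef\bigcup_{ij\in E(H),\ j>i}V(Q_{i,j})\ \cup\bigcup_{ij\in E(H),\ j<i}V(Q'_{i,j}) .
\]
Each $D_i$ is nonempty and connected, since all its paths start at $z_i$. For $j<i$, property $(*)$ shows that $D_i$ and $D_j$ can intersect only in $Q'_{i,j}\cap Q_{j,i}$, which is empty. Finally, if $ij\in E(H)$ and $j<i$, then $Q'_{i,j}\subseteq D_i$ is adjacent to $Q_{j,i}\subseteq D_j$. Thus the sets $D_i$ are the branch sets of an $H$ minor, and $G$ has a $K_r$ minor.
\end{proof}

This completes the proof of Theorem~\ref{th:core}. The applications use the following form of it, in which the scale $\Delta$ does not appear.

\begin{corollary}\label{cor:avg}
Given a connected $K_r$-minor-free graph $G=(V,E,w)$ and a probability measure $\mu$, one can find in expected polynomial time a $1$-Lipschitz function $f$ and a set $S\subseteq V$ with $|S|\le k$ such that
\[
\E_{x\sim\mu}d_G(x,S)\le C_0\,\spr_\mu(f),\qquad\text{where }C_0\eqdef2002 .
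\]
\end{corollary}

\begin{proof}
Let $\Delta_0$ be one tenth of the minimum edge length. Run Algorithm~\ref{alg:core} with $\Delta=\Delta_0,2\Delta_0,4\Delta_0,\dots$ until it returns a core $S$. This takes polynomially many runs, since no split exists once $\Delta$ reaches the diameter.

If the final value is $\Delta=\Delta_0$, then $B_G(S,5\Delta)=S$, and we set $\varrho\eqdef0$ and $f_1\eqdef0$. Otherwise the previous run returned a split $(X,Y)$ with $d_G(X,Y)>\Delta/2$, and we set $\varrho\eqdef5\Delta$ and $f_1\eqdef d_G(\cdot,X)$. Then $\spr_\mu(f_1)\ge2\cdot\frac1{400}\cdot\frac\Delta2$. In both cases $\varrho\le2000\spr_\mu(f_1)$ and $\mu(B_G(S,\varrho))\ge19/20$.

Let $f_2\eqdef d_G(\cdot,S)$. Considering only pairs with $f_2(y)\le\varrho$ gives $\spr_\mu(f_2)\ge\frac{19}{20}(\E f_2-\varrho)$. Hence $\E f_2\le2000\spr_\mu(f_1)+2\spr_\mu(f_2)$. Return $S$ together with whichever of $f_1,f_2$ has the larger spread.
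\end{proof}

\section{Rounding the Semidefinite Relaxations}\label{sec:sdp}

In this section we prove Theorem~\ref{th:sqrt}. The main step is a version of Theorem~\ref{th:ARV} whose loss depends on $r$ only.

\begin{lemma}\label{l:line}
Let $G=(V,E,w)$ be connected and $K_r$-minor-free. Let $d$ be a semimetric of negative type on $V$ with $d(u,v)\le w(uv)$ for all $uv\in E$. One can find in randomized polynomial time a function $f$ that is $1$-Lipschitz with respect to $d_G$ and satisfies
\[
\spr_\mu(f)\ge\frac{\E_{x,y\sim\mu}d(x,y)}{O(\sqrt{\ln r})} .
\]
\end{lemma}

\begin{proof}
By the triangle inequality, $d\le d_G$ on all pairs. Let $f$ and $S$ be given by Corollary~\ref{cor:avg}, and let $\alpha=O(\sqrt{\ln k})=O(\sqrt{\ln r})$ be as in Theorem~\ref{th:ARV}. Write $D\eqdef\E d(x,y)$ and $\eta\eqdef\E d_G(x,S)$. If $\eta\ge D/(8\alpha)$, then $\spr_\mu(f)\ge D/(8C_0\alpha)$ and we are done.

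Otherwise, let $s(x)$ be a $d_G$-nearest point of $S$ to $x$, and let $\nu$ be the law of $s(x)$ for $x\sim\mu$. Then $\E_{a,b\sim\nu}d(a,b)\ge D-2\eta$. Apply Theorem~\ref{th:ARV} to $(S,d,\nu)$ to obtain $g:S\to\R$. Since $d\le d_G$, the function
\[
\bar g(x)\eqdef\min_{a\in S}\big(g(a)+d_G(x,a)\big)
\]
extends $g$ to $V$ and is $1$-Lipschitz with respect to $d_G$. In particular $\E|\bar g(x)-g(s(x))|\le\eta$. Therefore
\[
\spr_\mu(\bar g)\ge\spr_\nu(g)-2\eta\ge\frac{D-2\eta}{\alpha}-2\eta\ge\frac D\alpha-4\eta\ge\frac D{2\alpha}. \qedhere
\]
\end{proof}

The rest is the standard rounding by thresholds. As usual, the semidefinite programs are solved to an accuracy that affects only constant factors.

\paragraph{Sparsest Cut.}
The Goemans--Linial relaxation minimizes $\sum_{uv\in E}c(uv)d(u,v)$ over semimetrics $d$ of negative type with $\E_{x,y\sim\mu}d(x,y)=1$. Let $d$ be optimal, with value $\sigma$. Normalized cut metrics are feasible, so $\sigma$ is at most half the optimal sparsity. Also $\sigma>0$, because $G$ is connected.

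Set $w(uv)\eqdef d(u,v)+\sigma/(|E|\,c(uv))$, so that $\sum_e c(e)w(e)=2\sigma$, and let $f$ be given by Lemma~\ref{l:line}. For $L_\theta\eqdef\{v:f(v)\le\theta\}$ we have
\[
\int_\R c(E(L_\theta,V\setminus L_\theta))\,d\theta\le2\sigma,\qquad
\int_\R\mu(L_\theta)\mu(V\setminus L_\theta)\,d\theta=\tfrac12\spr_\mu(f).
\]
Hence some $L_\theta$ has sparsity at most $4\sigma/\spr_\mu(f)=O(\sigma\sqrt{\ln r})$. This proves both the approximation ratio and the bound on the integrality gap.

\paragraph{Sparsest Separation.}
For $\ell:V\to\R$ write $\langle c,\ell\rangle\eqdef\sum_v c(v)\ell(v)$. The next lemma is the threshold rounding for vertex cuts, as in \cite{FHL08}.

\begin{lemma}\label{l:sweep}
Let $\ell:V\to\R_{>0}$ and $w(uv)\eqdef\ell(u)+\ell(v)$. Given a $1$-Lipschitz function $f$ with $\spr_\mu(f)>0$, one can find in polynomial time a separation of sparsity at most $4\langle c,\ell\rangle/\spr_\mu(f)$.
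\end{lemma}

\begin{proof}
Let $L_\theta\eqdef\{v:f(v)-\ell(v)\le\theta\}$ and $R_\theta\eqdef\{v:f(v)+\ell(v)\ge\theta\}$. These sets cover $V$. If $u\notin R_\theta$ and $v\notin L_\theta$, then $f(v)-f(u)>\ell(u)+\ell(v)$, so $uv\notin E$. Thus $(L_\theta,R_\theta)$ is a separation. Moreover,
\[
\int_\R c(L_\theta\cap R_\theta)\,d\theta=2\langle c,\ell\rangle,\qquad
\int_\R\mu(L_\theta)\mu(R_\theta)\,d\theta\ge\tfrac12\spr_\mu(f),
\]
where the second bound holds because $x\in L_\theta$ and $y\in R_\theta$ whenever $f(x)\le\theta\le f(y)$. There are $O(n)$ distinct separations of this form, and we return the sparsest.
\end{proof}

Consider the semidefinite program that minimizes $\langle c,\ell\rangle$ over $\ell\ge0$ and semimetrics $d$ of negative type, subject to $\E_{x,y\sim\mu}d(x,y)=1$ and $d(u,v)\le\ell(u)+\ell(v)$ for all $uv\in E$. Let $\sigma>0$ be its value. Take an optimal solution and increase each $\ell(v)$ by $\sigma/(n\,c(v))$, which makes $\ell$ positive and doubles its cost. Lemmas~\ref{l:line} and~\ref{l:sweep} then give a separation of sparsity $O(\sigma\sqrt{\ln r})$. We return the best among this separation and the separations $(\{v\},V)$ for $v\in V$.

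To analyze the algorithm, let $(L,R)$ be an optimal separation, of sparsity $\phi$, with $\mu(L)\le\mu(R)$. Let $Z\eqdef L\cap R$.
\begin{itemize}
\item If $\mu(Z)\ge\mu(L)/2$, then some $v\in Z$ has $c(v)/\mu(v)\le c(Z)/\mu(Z)\le2\phi$. So $(\{v\},V)$ has sparsity at most $2\phi$.
\item Otherwise $\mu(V\setminus L)=\mu(R)-\mu(Z)\ge\mu(R)/2$. The pair $d(u,v)=|\mathbf 1_L(u)-\mathbf 1_L(v)|$ and $\ell=\mathbf 1_Z$ satisfies the edge constraints, and $\E d(x,y)=2\mu(L)\mu(V\setminus L)\ge\mu(L)\mu(R)$. After normalization this shows that $\sigma\le\phi$.
\end{itemize}
In both cases the output has sparsity $O(\phi\sqrt{\ln r})$, which completes the proof of Theorem~\ref{th:sqrt}. The value of $r$ need not be known: one can try every $r\le n+1$ under a polynomial time limit and keep the best answer.

\section{An Absolute Constant Ratio}\label{sec:fpt}

In this section we prove Theorem~\ref{th:fpt} and Corollary~\ref{cor:tw}. We start with Sparsest Separation.

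A {\em routing} consists of a set $S\subseteq V$ with $|S|\le k$, a map $s:V\to S$ that fixes $S$, and a path $P(x)$ from $x$ to $s(x)$ for each $x\notin S$. Its {\em flow} through a vertex $v$ is $\varphi(v)\eqdef\mu\{x\notin S:v\in P(x)\}$. For $Z\subseteq V$ write $\varphi(Z)\eqdef\sum_{v\in Z}\varphi(v)$.

\begin{lemma}\label{l:route}
Given an instance of Sparsest Separation in a $K_r$-minor-free graph and a number $\Phi>0$, one can find in expected polynomial time one of the following.
\begin{enumerate}
\item A separation of sparsity at most $\Phi/2$.
\item A list of routings such that, for every $Z\subseteq V$, some routing in the list has $\varphi(Z)\le24C_0\,c(Z)/\Phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta\eqdef8C_0/\Phi$ and $T\eqdef n\lceil2\log_2n\rceil$. We maintain vertex lengths $\ell_t$, starting from $\ell_1(v)\eqdef1/c(v)$, and write $W_t\eqdef\langle c,\ell_t\rangle$. Thus $W_1=n$.

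In iteration $t=1,\dots,T$, apply Corollary~\ref{cor:avg} with the edge lengths $\ell_t(u)+\ell_t(v)$ to obtain $f$ and $S$. If $\spr_\mu(f)\ge8W_t/\Phi$, then Lemma~\ref{l:sweep} gives a separation of sparsity at most $\Phi/2$, and we stop. Otherwise $\E d_G(x,S)\le\eta W_t$. Route each $x\notin S$ along a shortest path to a nearest point of $S$, and let $\varphi_t$ be the flow of this routing. Every vertex of such a path is an endpoint of one of its edges, so
\begin{equation}\label{eq:cheap}
\sum_v\varphi_t(v)\ell_t(v)\le\E d_G(x,S)\le\eta W_t .
\end{equation}
If $\varphi_t$ is identically zero, this routing alone is the required list. Otherwise set
\[
\theta_t\eqdef\min_{v:\,\varphi_t(v)>0}\frac{c(v)}{\varphi_t(v)},\qquad
\ell_{t+1}(v)\eqdef\ell_t(v)\Big(1+\frac{\theta_t\varphi_t(v)}{c(v)}\Big).
\]
The update factors have polynomial bit length, and hence so do all the $\ell_t$.

Suppose that all $T$ iterations are completed. Let
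\[
\Theta\eqdef\sum_t\theta_t,\qquad
\Lambda\eqdef\max_v\sum_t\frac{\theta_t\varphi_t(v)}{c(v)} .
\]
By \eqref{eq:cheap}, $W_{t+1}\le W_t(1+\eta\theta_t)$, so $W_{T+1}\le ne^{\eta\Theta}$. Since $1+y\ge2^y$ for $y\in[0,1]$, we also have $W_{T+1}\ge2^\Lambda$. In each iteration $\theta_t\varphi_t(v)/c(v)=1$ for some $v$, so $\Lambda\ge T/n\ge2\log_2n$. Combining these bounds,
\[
\Lambda\le\log_2n+\frac{\eta\Theta}{\ln2}\le\frac\Lambda2+\frac{\eta\Theta}{\ln2},
\]
and hence $\Lambda\le3\eta\Theta$. For every $Z\subseteq V$ we conclude that $\sum_t(\theta_t/\Theta)\varphi_t(Z)\le3\eta\,c(Z)$. Therefore some $t$ has $\varphi_t(Z)\le3\eta\,c(Z)=24C_0\,c(Z)/\Phi$.
\end{proof}

Let $\phi$ be the optimal sparsity, and set $C\eqdef480C_0$. We have not tried to optimize this constant.

\begin{lemma}\label{l:improve}
There is a procedure that, given $\Phi>0$, runs in expected time $3^k$ times a polynomial, and finds a separation of sparsity at most $\Phi/2$ whenever $\Phi\ge C\phi$.
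\end{lemma}

\begin{proof}
Apply Lemma~\ref{l:route}. We may assume that it returns a list of routings. Let $\kappa\eqdef\Phi/2$. For every routing in the list, and each of the at most $3^k$ pairs $(S_1,S_2)$ with $S_1\cup S_2=S$, put $X\eqdef s^{-1}(S_1)$ and $Y\eqdef s^{-1}(S_2)$. Find a separation $(L,R)$ that minimizes
\[
J(L,R)\eqdef c(L\cap R)+\kappa\,\mu(X\setminus L)+\kappa\,\mu(Y\setminus R).
\]
This is a minimum cut computation. Keep the vertex capacities $c$ and make the edges of $G$ uncuttable. Join a source to each $x\in X$ by an edge of capacity $\kappa\mu(x)$, and join each $y\in Y$ to a sink by an edge of capacity $\kappa\mu(y)$. The procedure returns the sparsest separation found.

Assume $\Phi\ge C\phi$. Let $(L^*,R^*)$ be an optimal separation, and write $Z\eqdef L^*\cap R^*$ and $M\eqdef\mu(L^*)\mu(R^*)$, so that $c(Z)=\phi M$. Some routing in the list has
\[
\varphi(Z)\le\frac{24C_0\,\phi M}{\Phi}\le\frac M{20}.
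\]
For this routing, let $F$ be the set of $x\notin S$ whose path $P(x)$ meets $Z$. Then $\mu(F)\le\varphi(Z)\le M/20$. If $x\notin F$, then either $x=s(x)$, or $P(x)$ lies entirely in $L^*\setminus R^*$ or entirely in $R^*\setminus L^*$. Hence for the choice $S_1=S\cap L^*$ and $S_2=S\cap R^*$, both symmetric differences $X\triangle L^*$ and $Y\triangle R^*$ are contained in $F$. Using $\phi\le\Phi/20=\kappa/10$, the minimizer $(L,R)$ for this choice satisfies
\[
J(L,R)\le J(L^*,R^*)\le\phi M+2\kappa\cdot\frac M{20}\le\frac{\kappa M}5 .
\]
In particular $\mu(X\setminus L)\le M/5$. Since $M\le\mu(L^*)$,
\[
\mu(L)\ge\mu(X)-\frac M5\ge\mu(L^*)-\frac M{20}-\frac M5\ge\frac34\,\mu(L^*).
\]
In the same way $\mu(R)\ge\frac34\mu(R^*)$. The sparsity of $(L,R)$ is therefore at most
\[
\frac{\kappa M/5}{9M/16}=\frac{16}{45}\,\kappa<\frac\Phi2 . \qedhere
\]
\end{proof}

To prove Theorem~\ref{th:fpt} for Sparsest Separation, start with the separation $(V,V)$, whose sparsity is $c(V)$. Repeatedly apply Lemma~\ref{l:improve} with $\Phi$ equal to the current sparsity, as long as this halves the sparsity. Since $G$ is connected, $\phi\ge\min_vc(v)$, so there are polynomially many repetitions. When the process stops, $\Phi<C\phi$.

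For Sparsest Cut, fix any cut of finite sparsity $\Gamma$. Subdivide each edge $e$ by a vertex of capacity $c(e)$ and measure zero, and give each original vertex capacity $\Gamma$. The new graph is still $K_r$-minor-free, because $r\ge4$. Every cut yields a separation of the same sparsity. Conversely, consider a separation $(L,R)$ of the new graph. If $L\cap R$ contains an original vertex, then its sparsity is at least $\Gamma$, and we return the fixed cut. Otherwise the original vertices in $L$ form a cut of no larger sparsity. This completes the proof of Theorem~\ref{th:fpt}.

\begin{proof}[Proof of Corollary~\ref{cor:tw}]
This is the standard reduction \cite{BGHK95,FHL08}. Suppose we have an $\alpha$-approximation for Sparsest Separation in $K_r$-minor-free graphs. By the recursive construction in these papers, it suffices to find, for any given $X\subseteq V$ with $|X|\ge2$, a set of $O(\alpha t)$ vertices whose removal leaves at most $|X|/2$ vertices of $X$ in each component.

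While the remaining graph has a component $G'$ with more than $|X|/2$ vertices of $X$, give $G'$ unit capacities and the uniform measure $\mu$ on $X\cap V(G')$. Since $G'$ has treewidth at most $t$, it has a separation with at most $t+1$ common vertices whose two sides each have measure at least $1/3$. The approximation algorithm therefore finds a separation $(L,R)$, say with $\mu(L)\le\mu(R)$, such that
\[
|L\cap R|\le9\alpha(t+1)\,\mu(L)\le18\alpha(t+1)\,\frac{|L\cap X|}{|X|}.
\]
Add $L\cap R$ to the separator and delete $L$ from the remaining graph. The discarded part $L\setminus R$ has measure $1-\mu(R)\le1/2$, so it contains at most $|X|/2$ vertices of $X$. The deleted sets $L$ are disjoint, so the final separator has at most $18\alpha(t+1)$ vertices. Theorems~\ref{th:sqrt} and~\ref{th:fpt} now give the two claims.
\end{proof}

\begin{thebibliography}{FFIKLMZ24}

\bibitem[AG06]{AG06}
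I.~Abraham and C.~Gavoille. Object location using path separators. In {\em PODC}, 2006.

\bibitem[AGGNT19]{AGGNT19}
I.~Abraham, C.~Gavoille, A.~Gupta, O.~Neiman, and K.~Talwar. Cops, robbers, and threatening skeletons: Padded decomposition for minor-free graphs. {\em SIAM J. Comput.}, 48(3), 2019.

\bibitem[AL08]{AL08}
R.~Andersen and K.~J. Lang. An algorithm for improving graph partitions. In {\em SODA}, 2008.

\bibitem[ARV09]{ARV09}
S.~Arora, S.~Rao, and U.~Vazirani. Expander flows, geometric embeddings and graph partitioning. {\em J. ACM}, 56(2), 2009.

\bibitem[AST90]{AST90}
N.~Alon, P.~Seymour, and R.~Thomas. A separator theorem for nonplanar graphs. {\em J. Amer. Math. Soc.}, 3(4), 1990.

\bibitem[Bar96]{Bar96}
Y.~Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. In {\em FOCS}, 1996.

\bibitem[BGHK95]{BGHK95}
H.~L. Bodlaender, J.~R. Gilbert, H.~Hafsteinsson, and T.~Kloks. Approximating treewidth, pathwidth, frontsize, and shortest elimination tree. {\em J. Algorithms}, 18(2), 1995.

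\bibitem[BLR10]{BLR10}
P.~Biswal, J.~R. Lee, and S.~Rao. Eigenvalue bounds, spectral partitioning, and metrical deformations via flows. {\em J. ACM}, 57(3), 2010.

\bibitem[CF25]{CF25}
J.~Conroy and A.~Filtser. How to protect yourself from threatening skeletons: Optimal padded decompositions for minor-free graphs. In {\em STOC}, 2025. arXiv:2504.00278.

\bibitem[CLS26]{CLS26}
J.~Conroy, H.~Le, and J.~Spalding-Jamieson. $K_h$-minor-free graphs have balanced separators of size $O(h\sqrt n)$. arXiv:2611.00663, 2026.

\bibitem[FFIKLMZ24]{FFIKLMZ24}
A.~Filtser, T.~Friedrich, D.~Issac, N.~Kumar, H.~Le, N.~Mallek, and Z.~Zeif. Optimal padded decomposition for bounded treewidth graphs. Preprint, 2024.

\bibitem[FHL08]{FHL08}
U.~Feige, M.~Hajiaghayi, and J.~R. Lee. Improved approximation algorithms for minimum weight vertex separators. {\em SIAM J. Comput.}, 38(2), 2008.

\bibitem[FT03]{FT03}
J.~Fakcharoenphol and K.~Talwar. An improved decomposition theorem for graphs excluding a fixed minor. In {\em RANDOM-APPROX}, 2003.

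\bibitem[GK07]{GK07}
N.~Garg and J.~K\"onemann. Faster and simpler algorithms for multicommodity flow and other fractional packing problems. {\em SIAM J. Comput.}, 37(2), 2007.

\bibitem[KK17]{KK17}
L.~Kamma and R.~Krauthgamer. Metric decompositions of path-separable graphs. {\em Algorithmica}, 79(3), 2017.

\bibitem[Kos84]{Kos84}
A.~V. Kostochka. Lower bound of the Hadwiger number of graphs by their average degree. {\em Combinatorica}, 4(4), 1984.

\bibitem[KPR93]{KPR93}
P.~Klein, S.~A. Plotkin, and S.~Rao. Excluded minors, network decomposition, and multicommodity flow. In {\em STOC}, 1993.

\bibitem[Lin26]{Lin26}
X.~Lin. On separators in $K_h$-minor-free graphs. arXiv:2610.40270, 2026.

\bibitem[LR99]{LR99}
T.~Leighton and S.~Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. {\em J. ACM}, 46(6), 1999.

\bibitem[Ope26a]{Ope26a}
OpenAI. Near-square-root logarithmic integrality gaps for uniform sparsest cut. Preprint, github.com/openai/math, 2026.

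\bibitem[Ope26b]{Ope26b}
OpenAI. Constant-factor hardness of uniform sparsest cut. Preprint, github.com/openai/math, 2026.

\bibitem[PRS94]{PRS94}
S.~Plotkin, S.~Rao, and W.~D. Smith. Shallow excluded minors and improved graph decompositions. In {\em SODA}, 1994.

\bibitem[Rab08]{Rab08}
Y.~Rabinovich. On average distortion of embedding metrics into the line. {\em Discrete Comput. Geom.}, 39(4), 2008.

\bibitem[Tho84]{Tho84}
A.~Thomason. An extremal function for contractions of graphs. {\em Math. Proc. Cambridge Philos. Soc.}, 95(2), 1984.

\end{thebibliography}

\end{document}
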